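\documentclass[oneside, 12pt]{amsart}
\usepackage{amssymb, amsmath, mathrsfs}
\usepackage[english]{babel}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue, linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shH}{\mathscr{H}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liegl}{\mathfrak{gl}}
\newcommand{\liesl}{\mathfrak{sl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bl}{\operatorname{Bl}}
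\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\divisor}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\ra}{\rightarrow}
\newcommand{\quadand}{\quad\text{and}\quad}

\begin{document}

\title[Vector fields on surfaces of general type]{Vector fields on smooth surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the restricted Lie algebras of global vector fields on smooth surfaces of general type in
characteristic $p>0$. They are exactly $k^n$ and $\liegl_1(k)$. So any two vector fields commute, and the
connected automorphism group scheme is either unipotent or some $\mu_{p^m}$. The proof rests on a bound for the wild
ramification of nearby cycles. In the other direction, we show that every smooth projective variety of dimension at least two
has a purely inseparable alteration by a smooth variety of general type on which $\alpha_{p^m}^{\oplus N}$
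acts faithfully, for prescribed $m$ and $N$. We also realize each $\mu_{p^m}$ on a smooth surface that has ample dualizing sheaf
and is not uniruled. For $p\geq 3$, it was an open problem whether a smooth surface of general type with vector fields
must be uniruled.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper deals with two questions about infinitesimal symmetries of smooth surfaces of general type:
which Lie algebras of vector fields arise, and which surfaces carry vector fields. We first describe the background.

Let $k$ be an algebraically closed ground field of characteristic $p>0$, and $X$ be a smooth projective variety of general type.
The group scheme $\Aut_{X/k}$ is finite \cite{MDLM}, but it can be non-reduced. This happens precisely when the
restricted Lie algebra $\lieg=H^0(X,\Theta_{X/k})$ is non-zero, and it is the reason why moduli stacks of surfaces of general type
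fail to be Deligne--Mumford.

On the first question, Schr\"oer and Tziolas \cite{ST23} proved that for surfaces of general type and their canonical models,
$\lieg$ is one of
$$
k^n\quadand k^n\rtimes\liegl_1(k)\quadand \liesl_2(k).
$$
Here $k^n$ has trivial bracket and $p$-map, and $\liegl_1(k)$ is the Lie algebra of $\mu_p$. They realized semidirect products on canonical
models. In \cite{ST26} they showed that $\liesl_2(k)$ occurs on many surfaces of general type with rational double points,
but never on a smooth one. Our first main result gives the exact list in the smooth case:

\begin{maintheorem}
(See Thm.\ \ref{thm:abelian} and Cor.\ \ref{cor:list})
A restricted Lie algebra is isomorphic to $H^0(X,\Theta_{X/k})$ for some smooth surface $X$ of general type if and only if it is
$k^n$ with $n\geq 0$, or $\liegl_1(k)$. The group scheme $\Aut^0_{X/k}$ is unipotent in the first case, and isomorphic to some $\mu_{p^m}$
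in the second.
\end{maintheorem}

As in \cite{ST26}, we pass to a family of curves over $\PP^1$ and eventually use Szpiro's theorem on such families \cite{Szpiro}.
For $\liesl_2(k)$ the family is smooth. Two non-commuting vector fields merely give a family that is smooth over
the affine line, and in positive characteristics there are many such families of maximal variation. What we have to control is the wild
monodromy at infinity. We prove that its ramification breaks are at most $1/(p-1)$ whenever the vector field $u\,\partial/\partial u$ lifts to the total space
(Proposition \ref{prop:ramification}). The argument adapts Fontaine's method for bounding ramification \cite{Fontaine}
to nearby cycles. It follows that the family acquires stable reduction over another projective line, still with at most one singular fiber.

The second question is older. The examples of Kurke \cite{Kurke}, Lang \cite{Lang} and Russell \cite{Russell} are uniruled.
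Ekedahl \cite{Ekedahl} constructed further examples with rational double points, but their vector fields do not lift to the resolution.
Shepherd-Barron found smooth non-uniruled examples for $p=2$ (\cite{SB}, Theorem 5.3). Tziolas \cite{Tziolas} proved that a canonical model with vector
fields is unirational and simply connected if $p$ is large compared to $K^2$, and recorded in the introduction of that paper that no non-uniruled examples
like Shepherd-Barron's were known for $p\geq 3$. Our second main result says that, up to purely inseparable alteration, the presence of vector fields puts no restriction
at all on a variety:

\begin{maintheorem}
(See Thm.\ \ref{thm:alteration})
Let $S$ be a smooth projective variety of dimension at least two, and $m,N\geq 1$. Then there is a purely inseparable alteration $X\ra S$ of degree $p^{2m}$,
where $X$ is a smooth projective variety of general type with a faithful action of $\alpha_{p^m}^{\oplus N}$.
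\end{maintheorem}

The variety $X$ has the same fundamental group as $S$, and is uniruled only if $S$ is. For surfaces one can furthermore
arrange that $\Theta_{X/k}$ contains the pullback of any given invertible sheaf on $S$. The statement is modeled on \cite{ST26}, Theorem 5.1,
which produces alterations of surfaces with rational double points. There the singularities are moved by the action, so they cannot be resolved equivariantly.
Our construction starts instead from the explicit covering of the plane
$$
w^{q^2}=x^n+y^n+x^q,\qquad q=p^m,
$$
where $n+1$ is a large multiple of $q^2(q+1)$. Its singular points lie over a fixed line and over the origin. The summand $x^q$ does not change their position. It does change
the singularity over the origin, in such a way that many of the translations $w\mapsto w+\epsilon s(x,y)$ lift to a resolution. We then pull this back along a general net on $S$.

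A different construction deals with the multiplicative case:

\begin{maintheorem}
(See Thm.\ \ref{thm:multiplicative})
For each $m\geq 1$ there is a smooth projective surface $X$ that is not uniruled, with $\omega_X$ ample and $\Aut^0_{X/k}\simeq\mu_{p^m}$.
\end{maintheorem}

So the non-unipotent group schemes $\Aut^0_{X/k}$ for smooth surfaces of general type are now completely known.
For the unipotent ones we determine the Frobenius kernels and show that neither height nor embedding dimension is bounded. We do not classify them.

\emph{The sections are arranged as follows:}
Section \ref{sec:generalities} collects facts on inseparable coverings and on lifting infinitesimal actions.
The ramification bound is proved in Section \ref{sec:ramification} and applied to surfaces of general type in Section \ref{sec:surfaces}.
In Section \ref{sec:plane} we resolve the above covering of the plane, and in Section \ref{sec:nets} we transfer the result to arbitrary varieties.
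Section \ref{sec:multiplicative} contains the surfaces with multiplicative vector fields.

\section{Generalities}
\label{sec:generalities}

Throughout, $k$ is algebraically closed of characteristic $p>0$. Varieties are integral, and surfaces of general type are projective.
If $f:X\ra Y$ is a morphism with $\O_Y=f_*(\O_X)$, each vector field on $X$ induces one on $Y$. The vector fields on the blowing-up of a smooth surface
at a closed point correspond to the vector fields vanishing at that point.

Let $q$ be a power of $p$. An action of $\alpha_q$ on a variety $X$ is given by a homomorphism $\rho:\O_X\ra\O_X[\epsilon]$, where $\epsilon^q=0$, which
is the identity modulo $\epsilon$. It extends to the function field. The action lifts to a birational model $X'$ if and only if $\rho(\O_{X'})\subset\O_{X'}[\epsilon]$.
For normal $X'$ it suffices to check this in codimension one.

\begin{lemma}
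\label{lem:blowing-up}
Let $x\in X$ be a closed point, and suppose $\rho\equiv\id$ modulo $\maxid_x^c$ for some $c\geq 1$. Then the action lifts to $X'=\Bl_x(X)$, and there
$\rho\equiv \id$ modulo $\maxid_x^{c-1}\O_{X'}$.
\end{lemma}

\proof
Consider the chart on which $\maxid_x\O_{X'}$ is generated by $g\in\maxid_x$. Its ring is generated by the fractions $f/g$ with $f\in\maxid_x$.
We have $\rho(g)=g(1+a)$ and $\rho(f)=f+gb$ with $a,b\in\epsilon\maxid_x^{c-1}\O_{X'}[\epsilon]$. Hence $\rho(f/g)=(f/g+b)(1+a)^{-1}$.
\qed

\medskip
For an invertible sheaf $\shL$ on a variety $Y$, write $\alpha_q(\shL)$ for the kernel of the $q$-th power map $\shL\ra\shL^{\otimes q}$. This is a group scheme over $Y$,
locally isomorphic to $\alpha_q\times Y$. A map $\shN\ra\shL$ of invertible sheaves induces a homomorphism $\alpha_q(\shN)\ra\alpha_q(\shL)$, and
global sections $s_1,\ldots,s_N$ of $\shL$ induce a homomorphism $\alpha_q^{\oplus N}\times Y\ra\alpha_q(\shL)$.

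Now suppose that $Y$ is smooth of dimension $d\geq 2$. Let $Q\geq 4$ be a power of $p$ divisible by $q$, and $\gamma$ be a global section of $\shL^{\otimes Q}$.
The differential $d\gamma$ is a well-defined section of $\Omega^1_{Y/k}\otimes\shL^{\otimes Q}$, which we assume to be non-zero. Its zeros are called \emph{critical points}.
The equation $w^Q=\gamma$ defines a variety $X$ in the total space of $\shL$, and $X\ra Y$ is a finite universal homeomorphism.
The singular points of $X$ are those over the critical points, and $\omega_X$ is the pullback of $\omega_Y\otimes\shL^{\otimes Q-1}$.
The group scheme $\alpha_q(\shL)$ acts on $X$ by translating $w$.

Near a critical point $y\in Y$ we trivialize $\shL$ and add a constant to $w$, to achieve $\gamma\in\maxid_y^2$.
If $p\neq 2$ or $d$ is even, we call $y$ \emph{non-degenerate} if the quadratic part of $\gamma$ has non-degenerate polar form.
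If $p=2$ and $d$ is odd, we demand instead that the radical of the polar form is a line, on which neither the quadratic part nor the cubic part of $\gamma$ vanishes.
In both cases this is a dense open condition on $\maxid_y^2/\maxid_y^4$. Singularities of this kind were studied by Koll\'ar \cite{Kollar}. We need the following form:

\begin{lemma}
\label{lem:double points}
The point $x\in X$ over a non-degenerate critical point $y\in Y$ is an isolated singularity, and it has a resolution $X'\ra X$ consisting of at most $Q$ blowing-ups of closed points.
The pullback of $\omega_X$ is contained in $\omega_{X'}$. For each $s\in\maxid_y^Q$, the local $\alpha_q$-action $w\mapsto w+\epsilon s$ lifts to $X'$.
\end{lemma}

\proof
When a double point on a hypersurface is blown up, the exceptional divisor is a quadric, and the blowing-up is smooth at the smooth points of this quadric.

Suppose that $p\neq 2$ or $d$ is even. By the Morse Lemma, the singularity is formally given by $B(x_1,\ldots,x_d)=w^j$ with $j=Q$, where the quadratic form $B$
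has non-degenerate polar form. For $j\geq 4$, the blowing-up of such a point has exactly one singularity, with equation $B=w^{j-2}$. For $j=2,3$ it is smooth.

Suppose that $p=2$ and $d$ is odd. The Morse Lemma with one parameter gives an equation
$$
B(x_1,\ldots,x_{d-1})=c(x_0,w),\qquad c=w^Q+ax_0^2+bx_0^3+\ldots
$$
where $B$ has non-degenerate polar form, $ab\neq 0$, and the dots stand for higher powers of $x_0$. For any reduced plane curve $c=0$ of multiplicity two, the blowing-up of $B=c$ has
at most one singularity, and its equation is $B=c'$ with $c'$ the strict transform of $c$. So the number of steps is bounded by the $\delta$-invariant of the curve.
The derivative $\partial c/\partial x_0$ lies in the conductor, whence $2\delta\leq\dim k[[x_0,w]]/(c,x_0^2)=2Q$.

Each step has discrepancy $d-2\geq 0$, which gives the assertion on dualizing sheaves. The last assertion follows by applying Lemma \ref{lem:blowing-up} at most $Q$ times.
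\qed

\section{Vector fields and wild ramification}
\label{sec:ramification}

Let $f:X\ra C$ be a proper surjective morphism from a smooth variety to a smooth curve. Fix a closed point $c\in C$, a uniformizer $u\in\O_{C,c}$, and a prime $\ell\neq p$.
Set $K=k((u))$ and $\Gamma=\Gal(K^{\sep}/K)$, and write $\Gamma^r$ for the ramification subgroups in the upper numbering (\cite{Serre}, Chapter IV).
In this section we prove:

\begin{proposition}
\label{prop:ramification}
Suppose there is a vector field $D$ on a neighborhood of $f^{-1}(c)$ with $D(u)=u$. Then for all $r>1/(p-1)$, the group $\Gamma^r$ acts trivially on the
cohomology groups $H^i(X\otimes K^{\sep},\FF_\ell)$ of the geometric generic fiber.
\end{proposition}

The idea is that $D$ can be integrated over short distances, and then identifies neighboring Milnor fibers.
Fix a closed point $x\in f^{-1}(c)$, and write $A=k[[x_1,\ldots,x_d]]$ for the complete local ring. We regard $u$ as a non-zero element of $\maxid_A$.
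Given $R=k[[\varpi]]$ with valuation $v$, and a non-zero $a\in\maxid_R$, put
$$
A_a=R[[x_1,\ldots,x_d]]/(u-a).
$$
This is the complete local ring at $x$ of the base-change of $X$ along $k[[u]]\ra R$, $u\mapsto a$. It is flat over $R$.

\begin{lemma}
\label{lem:flow}
If $b=a(1+\eta)$ with $(p-1)v(\eta)>v(a)$, then the $R$-algebras $A_a$ and $A_b$ are isomorphic.
\end{lemma}

\proof
Define a continuous homomorphism $\theta:A\ra A[[t]]$ by
$$
\theta(x_i)=\sum_{\nu=0}^{p-1}D^\nu(x_i)\,t^\nu/\nu!.
$$
The truncated exponential $\sum_{\nu<p}D^\nu t^\nu/\nu!$ is a continuous ring homomorphism $A\ra A[t]/(t^p)$, so it coincides with $\theta$ modulo $t^p$. From $D(u)=u$ we get
$$
\theta(u)=u\cdot(1+t+t^2P(t))+t^pH(t)
$$
with $P\in k[t]$ and $H\in A[[t]]$. Both $\eta$ and $\eta^{p-1}/a$ belong to $\maxid_R$. Hence the right-hand side of
$$
s=1-\eta s^2P(\eta s)-\frac{\eta^{p-1}}{a}s^pH(\eta s)
$$
is a contraction of the $\varpi$-adically complete ring $A_a$, and the equation has a solution $s\in A_a$. Multiplying the equation by $a\eta$, we see that the substitution
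$t=\eta s$ turns $\theta(u)$ into $b\in A_a$. Thus $x_i\mapsto\theta(x_i)|_{t=\eta s}$ defines a homomorphism of $R$-algebras $A_b\ra A_a$.
Modulo $\varpi$ it is the identity of $A/uA$. Both rings are $R$-flat and complete, so it is bijective.
\qed

\medskip
\emph{Proof of Proposition \ref{prop:ramification}.}
Let $M=(R^i\Psi\,\FF_\ell)_x$ be a stalk of the sheaves of nearby cycles (\cite{SGA7}, Expos\'e XIII). This is a finite $\Gamma$-module.
We first show that $\Gamma^r$ acts trivially on $M$.

Put $E=k((\varpi))$. Each non-zero $a\in\maxid_R$ defines a finite field extension $\iota_a:K\ra E$, $u\mapsto a$. The resulting Galois module $\iota_a^*M$ over $E$
is the stalk of the nearby cycles for the base-changed family. By Berkovich's comparison theorem (\cite{Berkovich}, Theorem 3.1), such a stalk together with its Galois action depends
only on the complete local ring, viewed as an $R$-algebra. So Lemma \ref{lem:flow} gives
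\begin{equation}
\label{eq:close embeddings}
\iota_a^*M\simeq\iota_b^*M\qquad\text{provided that $(p-1)\,v(b/a-1)>v(a)$.}
\end{equation}
From here we argue as Fontaine (\cite{Fontaine}, Proposition 1.5) and Yoshida \cite{Yoshida}.
Let $L=k((\pi))$ be the Galois extension of $K$ whose group $G$ is the image of $\Gamma$ in $\Aut(M)$, and put $e=|G|$. If $L/K$ is tame there is nothing to prove.
Otherwise let $j\geq 1$ be the largest integer with $G_j\neq 1$. Normalize the valuation by $v(\pi)=1$. The Herbrand function $\varphi$ is given by
\begin{equation}
\label{eq:herbrand}
e+e\varphi(t)=\sum_{\sigma\in G}\min\{v(\sigma\pi-\pi),\,t+1\},\qquad t\geq -1,
\end{equation}
see \cite{Serre}, Chapter IV, \S3. We have to show $\varphi(j)\leq 1/(p-1)$.

Suppose this fails. Take $\varpi=\pi^{1/N}$ with $N$ large, let $a=u\in L\subset E$, and choose $b\in E$ with
$$
v(b-a)=e+e\varphi(j)-1/N.
$$
This is possible because $e\varphi(j)$ is an integer. Since $v(a)=e$, the condition in \eqref{eq:close embeddings} holds.
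The module $\iota_a^*M$ is trivial, hence so is $\iota_b^*M$, and therefore $\iota_b$ extends to an embedding $L\ra E$. Let $\pi'\in\maxid_R$ be the image of $\pi$.
Write $u=U(\pi)$ with a power series $U$ over $k$. Then $b=U(\pi')$, and Weierstra\ss{} Preparation shows that $b-a=U(\pi')-U(\pi)$ equals $\prod_\sigma(\pi'-\sigma\pi)$ up to a unit.
Let $t+1$ be the largest of the numbers $v(\pi'-\sigma\pi)$, attained at $\sigma_0$. Then $v(\pi'-\sigma\pi)=\min\{v(\sigma_0\pi-\sigma\pi),t+1\}$ for all $\sigma$, so \eqref{eq:herbrand} yields
$v(b-a)=e+e\varphi(t)$. In other words,
$$
e\varphi(j)-e\varphi(t)=1/N.
$$
This forces $t<j$, and thus $t\leq j-1/N$. But $e\varphi$ has slope $|G_j|\geq 2$ on the interval $[j-1,j]$, so the left-hand side is at least $2/N$, contradiction.

We have shown that $\Gamma^r$ acts trivially on the stalks of the constructible sheaves $R^i\Psi\,\FF_\ell$ at all closed points, hence on the sheaves themselves.
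Since $f$ is proper, there is a spectral sequence from their cohomology on $f^{-1}(c)$ to $H^*(X\otimes K^{\sep},\FF_\ell)$. So $\Gamma^r$ acts on the abutment through an $\ell$-group.
As $\Gamma^r$ is a pro-$p$-group, this action is trivial.
\qed

\section{Surfaces of general type}
\label{sec:surfaces}

We now come to the structure of infinitesimal automorphisms:

\begin{theorem}
\label{thm:abelian}
Let $X$ be a smooth surface of general type. Then $\lieg=H^0(X,\Theta_{X/k})$ is abelian, and one of the following holds:
\begin{enumerate}
\item $\lieg\simeq k^n$ for some $n\geq 0$, and $\Aut^0_{X/k}$ is unipotent.
\item $\lieg\simeq\liegl_1(k)$, and $\Aut^0_{X/k}\simeq\mu_{p^m}$ for some $m\geq 1$.
\end{enumerate}
\end{theorem}

This contains \cite{ST26}, Theorem 4.1. We deduce it from the following statement on fibrations.

\begin{proposition}
\label{prop:pencil}
Let $X$ be a smooth surface of general type, and $f:X\ra\PP^1$ be a morphism with $\O_{\PP^1}=f_*(\O_X)$. Then the image of
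$H^0(X,\Theta_{X/k})\ra H^0(\PP^1,\Theta_{\PP^1/k})$ has dimension at most one.
\end{proposition}

\proof
Suppose the image contains a two-dimensional subspace. Since $\Theta_{\PP^1/k}=\O_{\PP^1}(2)$, its members have at most one common zero. Choose the coordinate
so that there is none on $\AA^1$, and let $u$ be the standard uniformizer at infinity.
If a vector field on $X$ induces one that does not vanish at $t\in\PP^1$, then $f$ is smooth along $f^{-1}(t)$. So $f$ is smooth over $\AA^1$.
The fibers have genus at least two, because $\omega_X$ is big.
If there is no common zero, $f$ is smooth over $\infty$ as well. Otherwise the subspace consists of all vector fields vanishing at $\infty$, and thus contains $u\,\partial/\partial u$.
In this case Proposition \ref{prop:ramification} applies.

Choose a prime $\ell\geq 3$ different from $p$. Let $B\ra\PP^1$ be the Galois covering by a smooth projective curve whose group is the monodromy group of $R^1f_*(\FF_\ell)$ on $\AA^1$.
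It is \'etale over $\AA^1$. Write $\nu$ for the number of points over $\infty$, and let $G$ be the inertia group at one of them, of order $e$.
We claim that the exponent $\delta$ of the different at this point satisfies
$$
\delta\leq 2e-2.
$$
In the tame case $\delta=e-1$. In the wild case, let $j\geq 1$ be the largest integer with $G_j\neq 1$. Proposition \ref{prop:ramification} gives $\varphi(j)\leq 1$, and therefore
$$
\delta=\sum_{i=0}^j(|G_i|-1)=e+e\varphi(j)-(j+1)\leq 2e-2.
$$
The Riemann--Hurwitz Formula now reads $2g(B)-2=\nu(\delta-2e)\leq-2\nu$. Consequently $B\simeq\PP^1$ and $\nu=1$.

Over $k(B)$, the $\ell$-torsion points on the jacobian of the generic fiber are rational. By Raynaud's criterion (\cite{SGA7}, Expos\'e IX, Proposition 4.7) the jacobian has
semiabelian reduction, so the curve has stable reduction (\cite{DM}, Theorem 2.4). Its minimal regular model is thus a semistable family over $B\simeq\PP^1$ with at most one singular fiber.
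By Szpiro \cite{Szpiro}, a non-isotrivial semistable family over the projective line has at least three singular fibers, and Nguyen \cite{Nguyen} improved this to four.
So our family is isotrivial, and all fibers of the stable model are isomorphic to one smooth curve $C$.
Such a family becomes constant on a finite \'etale covering of $B$, hence equals $C\times B$.
We obtain a separable dominant rational map $C\times\PP^1\dashrightarrow X$. Then all plurigenera of $X$ vanish, contradiction.
\qed

\medskip
\emph{Proof of Theorem \ref{thm:abelian}.}
We may assume that there is a non-zero $D\in\lieg$. For each $D'\in\lieg$, the section $D\wedge D'$ of $\omega_X^{\otimes -1}$ vanishes. Thus $\lieg=V\cdot D$ for a finite-dimensional
subspace $V\subset k(X)$ containing $1$.

Suppose $D(s)\neq 0$ for some $s\in V$, and put $D'=sD$. At a point where $D$ does not vanish, $s$ is regular. At a point where $D'$ does not vanish, $1/s$ is regular.
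So both vector fields vanish at each point of indeterminacy of $s:X\dashrightarrow\PP^1$, and lift to the blowing-up of such a point. After finitely many blowing-ups we may assume
that $s$ is a morphism. Let $X\ra C\ra\PP^1$ be its Stein factorization. The vector field $\bar D$ induced on the smooth curve $C$ is non-zero, since $\bar D(s)\neq 0$, and $D'$ induces $s\bar D$.
These are linearly independent. Hence $C\simeq\PP^1$, in contradiction to Proposition \ref{prop:pencil}.

So $D(V)=0$. It follows that $\lieg$ is abelian, and $(sD)^p=s^pD^p$ for all $s\in V$. Write $D^p=cD$ with $c\in V$. If $c=0$, then $\lieg\simeq k^n$.
If $c\neq 0$, the set $V\smallsetminus\{0\}$ is stable under $s\mapsto s^pc$. The valuation $v$ of a prime divisor on $X$ takes only finitely many values on this set, and these are
stable under $i\mapsto pi+v(c)$. This map has only one finite orbit in $\QQ$, namely its fixed point. Therefore $v(s)=v(1)=0$ for all non-zero $s\in V$ and all $v$. Thus $V=k$ and $\lieg\simeq\liegl_1(k)$.

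Finally, $G=\Aut^0_{X/k}$ is finite and connected, and the subquotients $G[F^{i+1}]/G[F^i]$ of its Frobenius kernels embed into Frobenius pullbacks of $G[F]$.
In the first case $G[F]=\alpha_p^{\oplus n}$, so $G$ is unipotent. In the second case $G$ is a connected iterated extension of copies of $\mu_p$, hence
diagonalizable (\cite{DG}, Chapter IV, \S1). Its Lie algebra is one-dimensional, so its character group is a cyclic $p$-group.
\qed

\section{Inseparable coverings of the plane}
\label{sec:plane}

Fix $q=p^m$ with $m\geq 1$, and put $Q=q^2$. Given an integer $r\geq 1$, we set
$$
e=(q+1)r\quadand n=Qe-1\quadand M=q(n-1)+n.
$$
Then $n\equiv M\equiv -1$ modulo $p$, the numbers $q,n,M$ are pairwise coprime, and we have $n>q$ and $M>qn$. From $n\geq q^3r$ we also get
\begin{equation}
\label{eq:inequality}
q^2rM=n(n+1)-q^3r\geq n^2.
\end{equation}
Consider the homogeneous polynomial
$$
\gamma=T_0(T_1^n+T_2^n)+T_0^{n+1-q}T_1^q
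$$
of degree $Qe$, and the covering $V_0\ra\PP^2$ given by $w^Q=\gamma$ in the total space of $\O_{\PP^2}(e)$.
The last summand of $\gamma$ is a $q$-th power, so the partial derivatives are $T_1^n+T_2^n$ and $-T_0T_1^{n-1}$ and $-T_0T_2^{n-1}$.
Hence the set $\Lambda\subset\PP^2$ of critical points consists of $P=(1:0:0)$ and the $n$ points with $T_0=T_1^n+T_2^n=0$. In particular, $V_0$ is a normal surface.

Multiplication by $T_0^QT_2^{qr+1}$ maps $\O_{\PP^2}(r-Q-1)$ to $\O_{\PP^2}(e)$, and thus defines an action of $\alpha_q(\O_{\PP^2}(r-Q-1))$ on $V_0$.
The point of the following result is that $r-Q-1$ tends to infinity with $r$.

\begin{proposition}
\label{prop:plane}
There is a resolution of singularities $V\ra V_0$ that is an isomorphism over $\PP^2\smallsetminus\Lambda$ and has the following properties:
\begin{enumerate}
\item The action of $\alpha_q(\O_{\PP^2}(r-Q-1))$ lifts to $V$.
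\item The dualizing sheaf $\omega_V$ contains the pullback of $\O_{\PP^2}((q-1)e-3)$.
\end{enumerate}
\end{proposition}

Most of the work concerns the point $P$. With $x=T_1/T_0$ and $y=T_2/T_0$, the part of $V_0$ over the chart $T_0\neq 0$ is the hypersurface $U_0\subset\AA^3$ defined by
$$
\Phi=(w^q-x)^q-x^n-y^n.
$$
Its only singular point is the origin. We replace the coordinate $x$ by
$$
z=w^q-w^n-x.
$$
Then $\Phi=z^q+w^{qn}-y^n-(w^q-w^n-z)^n$. Expanding the last power and using $n\equiv-1$, we obtain
$$
\Phi=z^q-y^n-w^M+\Phi',
$$
where $\Phi'$ is a linear combination of the monomials $w^{q(n-i)+n(i-l)}z^l$ with $1\leq i\leq n$ and $0\leq l\leq i$ and $(i,l)\neq(1,0)$.
Assign to $(w,y,z)$ the weights
$$
\nu_0=(qn,\,qM,\,nM).
$$
This is a primitive vector, and each of $z^q,y^n,w^M$ has weight $qnM$. The weight of a monomial in $\Phi'$, divided by $qn$, equals
$$
qn+i(n-q)+l(M/q-n).
$$
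This is strictly larger than $qn+n-q=M$. So the Newton polyhedron of $\Phi$ is that of $z^q-y^n-w^M$, and we can use a toric resolution, as in \cite{Varchenko}.

Write $e_w,e_y,e_z$ for the standard basis vectors. The weighted blowing-up of $\AA^3$ with weights $\nu_0$ is the toric variety obtained by subdividing the positive octant at $\nu_0$.
Remove its three torus-fixed points. The remaining singularities come from the three cones spanned by $\nu_0$ and one of $e_w,e_y,e_z$.
Apply the minimal regular subdivision to these two-dimensional cones, and let $W\ra\AA^3$ be the resulting smooth toric threefold. The morphism is an isomorphism outside the origin.
Let $U\subset W$ be the strict transform of $U_0$.

\begin{lemma}
\label{lem:toric resolution}
The morphism $U\ra U_0$ is a resolution of singularities.
\end{lemma}

\proof
For weights in the interior of one of the three maximal cones of the weighted blowing-up, the initial form of $\Phi$ is a single monomial. So the strict transform avoids the three removed points,
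and $U\ra U_0$ is proper. Now let $O\subset W$ be a torus orbit over the origin. For weights in the relative interior of its cone, the initial form of $\Phi$
consists of at least two of the terms $z^q,-y^n,-w^M$. Its derivative with respect to $y$ or to $w$ is therefore a non-zero monomial, so it defines a smooth hypersurface in the three-dimensional torus.
This hypersurface is the preimage of the scheme $U\cap O$ under the projection from the torus onto $O$. Hence $U\cap O$ is a smooth divisor in $O$, and $U$ is smooth along it.
\qed

\medskip
The exceptional divisors on $W$ correspond to monomial valuations $\nu$, which we identify with the primitive vectors $(\nu(w),\nu(y),\nu(z))$.
The rays in the minimal subdivision of a two-dimensional cone are generated by lattice points in the triangle whose vertices are the origin and the two primitive generators
(\cite{Fulton}, Section 2.6). So each of our valuations is the sum of $\lambda\nu_0$ and $\mu$ times a standard basis vector, with $\lambda>0$ and $0\leq\mu\leq 1$. This gives
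\begin{equation}
\label{eq:valuations}
\begin{gathered}
\lambda qn\leq\nu(w)\leq\lambda qn+1,\qquad \lambda nM\leq\nu(z)\leq\lambda nM+1,\\
\nu(y)\geq\max\{\lambda qM,1\},\qquad \nu(\Phi)=\lambda qnM.
\end{gathered}
\end{equation}

\begin{lemma}
\label{lem:action lifts}
Put $s=y^{qr+1}$. The $\alpha_q$-action on $U_0$ that fixes $x,y$ and sends $w$ to $w+\epsilon s$ lifts to $U$.
\end{lemma}

\proof
The same formulas define an action $\rho$ on $\AA^3$. It suffices to lift it to $W$, because $U$ is the closure of a stable subscheme.
Since $\epsilon^q=0$, the action is given in the new coordinates by
$$
\rho(w)=w+\epsilon s,\qquad\rho(y)=y,\qquad\rho(z)=z+w^n-(w+\epsilon s)^n.
$$
Let $\nu$ be the valuation of an exceptional divisor. From \eqref{eq:inequality} and \eqref{eq:valuations} we get
$$
\nu(s)\geq\lambda q^2rM+1\geq\lambda n^2+1\geq\nu(w).
$$
For $1\leq i\leq n$ it follows that
$$
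\nu(s^iw^{n-i})\geq\nu(s)+(n-1)\nu(w)\geq\lambda n^2+1+\lambda qn(n-1)=\lambda nM+1\geq\nu(z).
$$
So $\rho$ multiplies each of $w,y,z$ by an element of $1+\epsilon\O_\nu[\epsilon]$, where $\O_\nu$ is the valuation ring. As $\nu$ is monomial, the same holds for
every non-zero polynomial in $w,y,z$, and then for every non-zero rational function. Thus $\rho(\O_\nu)\subset\O_\nu[\epsilon]$. Since $W$ is normal, the action lifts.
\qed

\begin{lemma}
\label{lem:forms lift}
Put $a=(Q-q)e$. The sections of $y^a\omega_{U_0}$ extend to regular $2$-forms on $U$.
\end{lemma}

\proof
The sheaf $y^a\omega_{U_0}$ is generated by the residue of $y^a\,dw\wedge dy\wedge dz/\Phi$. Along the exceptional divisor with valuation $\nu$, this $3$-form has order
$$
a\nu(y)+\nu(w)+\nu(y)+\nu(z)-1-\nu(\Phi)\geq\lambda M(aq+n-qn).
$$
The right-hand side is positive, since $aq=(q-1)(n+1)$. So the only pole of the $3$-form on $W$ is a simple pole along $U$, and its residue is regular.
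\qed

\medskip
\emph{Proof of Proposition \ref{prop:plane}.}
The sheaf $\omega_{V_0}$ is the pullback of $\O_{\PP^2}((Q-1)e-3)$. Via multiplication by $T_2^a$, it contains the pullback of $\O_{\PP^2}((q-1)e-3)$.
We use this inclusion for (ii). Both assertions are now local at the points of $\Lambda$. Over $P$ we take the resolution $U\ra U_0$, and apply Lemma \ref{lem:action lifts} and Lemma \ref{lem:forms lift}.
At the other points of $\Lambda$, the two factors in $\gamma=T_0\cdot(T_1^n+T_2^n+T_0^{n-q}T_1^q)$ give local coordinates. So these critical points are non-degenerate,
and Lemma \ref{lem:double points} applies, thanks to the factor $T_0^Q$ in the action.
\qed

\medskip
Note that $V$ is projective, being a smooth proper surface.

\section{Nets and alterations}
\label{sec:nets}

We now carry the surfaces of the previous section over to arbitrary varieties.

\begin{theorem}
\label{thm:alteration}
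Let $S$ be a smooth projective variety of dimension $d\geq 2$, and $m,N\geq 1$. Then there is an alteration $X\ra S$ whose function field extension is purely inseparable of degree $p^{2m}$,
such that the following holds:
\begin{enumerate}
\item The variety $X$ is smooth, projective and of general type.
\item The group scheme $\alpha_{p^m}^{\oplus N}$ acts faithfully on $X$, by automorphisms over $S$.
\end{enumerate}
If $d=2$ and $\shA$ is a given invertible sheaf on $S$, one may also assume that $\Theta_{X/k}$ contains the pullback of $\shA$.
\end{theorem}

We keep the notation $q=p^m$ and $Q=q^2$. Choose a very ample invertible sheaf $\shH$ on $S$ such that $\omega_S\otimes\shH^{\otimes 2}$ is ample, and
$H^0(S,\shH)\ra\shH/\maxid_s^4\shH$ is surjective for all closed points $s\in S$. By a \emph{net} we mean a triple $h=(h_0,h_1,h_2)$ of global sections of $\shH$.

For a general net, the base locus $Z\subset S$ is smooth of codimension three, and empty if $d=2$. On $S'=\Bl_Z(S)$ the net defines a morphism $f:S'\ra\PP^2$.
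Its fibers are intersections of two members of the net. They have dimension $d-2$, so $f$ is flat. It is smooth along the exceptional divisor $Z\times\PP^2$.
Write $\Delta\subset\PP^2$ for the closed set of points over which $f$ is not smooth. By Bertini's Theorem, any given point of $\PP^2$ lies outside $\Delta$ for general $h$.
In particular, for the generic net, which is defined over the function field of the space of nets, $\Delta$ is contained in a curve of some degree $c$.
Spreading out, we see that $\Delta$ lies on a curve of degree $c$ for all general nets. The integer $c$ depends only on $S$ and $\shH$.

Now choose $r$ so large that
$$
t=r-Q-1-Qc\geq N,
$$
and let $e$, $\gamma$, $\Lambda$ and $V$ be as in Section \ref{sec:plane}. The net is chosen last.

\begin{lemma}
\label{lem:general net}
For a general net, $\Lambda$ is disjoint from $\Delta$, and all critical points of $f^*(\gamma)$ outside $f^{-1}(\Lambda)$ are non-degenerate. These critical points lie over $\Delta$.
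\end{lemma}

\proof
The first assertion holds because $\Lambda$ is finite. At a critical point outside $f^{-1}(\Lambda)$ the morphism $f$ cannot be smooth. So the point lies over $\Delta$, and belongs to $S\smallsetminus Z$.

Fix a closed point $s\in S$, and consider the affine space of all nets with a prescribed value $h(s)\neq 0$ whose image $y\in\PP^2$ is not in $\Lambda$.
Let $\bar\gamma$ be the function obtained from $\gamma$ by trivializing $\O_{\PP^2}(e)$ near $y$. Then $\bar\gamma-\bar\gamma(y)$ is part of a coordinate system at $y$.
By our choice of $\shH$, the $3$-jet of $f$ at $s$ is unconstrained. More precisely, sending $h$ to the class of $f^*(\bar\gamma-\bar\gamma(y))$ defines a smooth surjection from our affine space onto $\maxid_s/\maxid_s^4$.
In the latter space, critical jets have codimension $d$, and degenerate critical jets have codimension at least $d+1$. Letting $h(s)$ and $s$ vary, we conclude that the nets
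having a degenerate critical point outside $f^{-1}(\Lambda)$ are not dense.
\qed

\medskip
\emph{Proof of Theorem \ref{thm:alteration}.}
Choose a general net, and form the projective scheme
$$
X_0=S'\times_{\PP^2}V.
$$
Over $\PP^2\smallsetminus\Delta$ it is smooth over $V$, hence smooth. Over $\PP^2\smallsetminus\Lambda$ it is the covering $w^Q=f^*(\gamma)$ of $S'$. This second open set is dense, because $X_0$ is flat over $V$.
By Lemma \ref{lem:general net} the two open sets cover $X_0$. So $X_0$ is a variety, it is purely inseparable of degree $Q$ over $S$, and its singularities lie over non-degenerate critical points.
Let $X\ra X_0$ be the resolution from Lemma \ref{lem:double points}.

The dualizing sheaf of $X_0$ is the tensor product of the pullbacks of $\omega_V$ and $\omega_{S'/\PP^2}=\omega_{S'}\otimes f^*\O_{\PP^2}(3)$. By Proposition \ref{prop:plane} and Lemma \ref{lem:double points},
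the sheaf $\omega_X$ contains the pullback of $\omega_{S'}\otimes f^*\O_{\PP^2}((q-1)e)$. We have $(q-1)e\geq 2$, and $\omega_{S'}\otimes f^*\O_{\PP^2}(2)$ is the pullback of the ample sheaf $\omega_S\otimes\shH^{\otimes2}$.
Thus $\omega_X$ is big, which proves (i).

By base-change from $V$, the group scheme $\alpha_q(f^*\O_{\PP^2}(r-Q-1))$ acts on $X_0$. Let $\sigma\neq 0$ be a form of degree $c$ that vanishes on $\Delta$.
Multiplication by $\sigma^Q$ yields an action of $\alpha_q(f^*\O_{\PP^2}(t))$ on $X_0$. The singular points of $X_0$ lie over $\Delta$, so this action lifts to $X$, again by Lemma \ref{lem:double points}.
Choose linearly independent forms $s_1,\ldots,s_N$ of degree $t$. They give an action of $\alpha_q^{\oplus N}$ on $X$, with
$$
w\longmapsto w+T_0^QT_2^{qr+1}\sigma^Q\cdot(\epsilon_1s_1+\ldots+\epsilon_Ns_N).
$$
This is faithful, which proves (ii).

Finally suppose $d=2$. Then $f^*\O_{\PP^2}(t)=\shH^{\otimes t}$, and the derivative of the action embeds the pullback of this sheaf into $\Theta_{X/k}$. For $r$ sufficiently large, $\shH^{\otimes t}$ contains $\shA$.
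\qed

\begin{corollary}
\label{cor:topology}
In the above situation, $\pi_1(X)\ra\pi_1(S)$ is bijective. If $S$ is not uniruled, then neither is $X$.
\end{corollary}

\proof
The second statement holds because $X\ra S$ is generically finite and surjective. For the first, note that $k(X)$ and $k(S)$ have the same absolute Galois group, so the map is surjective.
Outside a closed set of codimension two in $S$, the morphism $X\ra S$ is a finite universal homeomorphism. So each finite \'etale covering of $X$ descends to this open set, and extends to $S$
by purity of the branch locus. This gives injectivity.
\qed

\begin{corollary}
\label{cor:additive}
Let $S$ be a smooth projective surface, and $n\geq 0$. Then there is a purely inseparable alteration $X\ra S$ by a smooth surface of general type with $H^0(X,\Theta_{X/k})\simeq k^n$.
\end{corollary}

\proof
Apply Theorem \ref{thm:alteration} with $m=1$ and $N=n+1$. By Theorem \ref{thm:abelian}, the Lie algebra is $k^{n'}$ for some $n'>n$.
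All vector fields are proportional over the function field. So as long as there are non-zero ones, blowing up a general point lowers the dimension by exactly one.
\qed

\section{Multiplicative vector fields}
\label{sec:multiplicative}

It remains to realize the second case of Theorem \ref{thm:abelian}.

\begin{theorem}
\label{thm:multiplicative}
For each $q=p^m$ with $m\geq 1$, there is a smooth projective surface $X$ such that $\omega_X$ is ample, $\Aut^0_{X/k}\simeq\mu_q$, and $X$ contains only finitely many rational curves.
\end{theorem}

The construction combines a Frobenius base-change, as in \cite{ST26}, Section 5, with a covering branched along an arrangement of lines. Such coverings go back to Hirzebruch \cite{Hirzebruch}, and
the arrangement below was used by Easton \cite{Easton}. The base-change creates rational double points of type $A_{q-1}$, and the covering is designed to remove them. Put
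$$
N=p^2+p+1\quadand n=q(p+1).
$$
These integers are coprime. The plane $\PP^2$ contains $N$ points $x_j$ and $N$ lines $L_i$ that are defined over $\FF_p$. Each of the points lies on $p+1$ of the lines, and vice versa.
Choose a point $o\in\PP^2$ outside all the $L_i$, and a line $L_\infty$ through $o$ that avoids the $x_j$. Let $S\ra\PP^2$ be the blowing-up of $o$ and the $x_j$, with exceptional curves $B_0$ and $A_j$.
Write $B_1,\ldots,B_N$ for the strict transforms of the $L_i$.

Projection from $o$ gives a ruling $S\ra\PP^1$, for which $B_0,\ldots,B_N$ are pairwise disjoint sections. Let $B$ be their sum, and $F$ be the fiber given by $L_\infty$, lying over $\infty\in\PP^1$.
A line through $o$ contains at most one $x_j$. So there are $N$ singular fibers, each consisting of some $A_j$ and one further curve, meeting in a node.
Let $g_0$ be a rational function with divisor $\sum L_i-NL_\infty$ on $\PP^2$. On $S$ we have
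$$
\divisor(g_0)=B_1+\ldots+B_N-NB_0+(p+1)\sum A_j-NF.
$$

Let $E$ be an ordinary elliptic curve, and $\delta\neq 0$ be a global vector field on $E$. Choose a morphism $E^{(q)}\ra\PP^1$ of degree $p+1$. It is separable, so after composing with an automorphism of $\PP^1$
it is \'etale over the $N$ points with singular fiber. Let $\psi:E\ra\PP^1$ be its composition with the iterated relative Frobenius, and put
$$
Y=S\times_{\PP^1}E.
$$
The singular points of this normal surface lie over the nodes. Their complete local rings are $k[[\xi,\zeta,\tau]]/(\xi\zeta-\tau^q)$, where $\xi=0$ is a local equation for $A_j$.
Since $\psi$ factors over Frobenius, $\delta$ extends to a vector field on $Y$ that annihilates $k(S)$. We denote the preimage of $B$ in $Y$ by $B_Y$.

The divisor $\psi^*(\infty)$ has degree $n$, and $E(k)$ is divisible. So there are a divisor $C$ and a rational function $g_1$ on $E$ with
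$$
\divisor(g_1)=N\psi^*(\infty)-nC.
$$
All multiplicities in this divisor are divisible by $p$. Hence $dg_1/g_1$ is regular, and $\delta(g_1)=\lambda g_1$ for some $\lambda\in k$. We may assume $\lambda\neq 0$.
Indeed, choose a point $P\in E$ of order $q$, and a function $g_2$ with divisor $q(P)-q(0)$. This is not a $p$-th power, so if $\lambda=0$ we can replace $g_1$ by $g_1g_2^{p+1}$, and adjust $C$.

Put $g=g_0g_1\in k(Y)$. Then $\delta(g)=\lambda g$. Let $\pi:X\ra Y$ be the normalization in the field extension given by
$$
w^n=g.
$$
This has degree $n$, because $g$ has a simple zero along the preimage of $B_1$. The field $k(X)$ is graded by $\ZZ/n\ZZ$, with $w$ in degree one.

\begin{lemma}
\label{lem:covering smooth}
The surface $X$ is smooth, and the grading defines an action of $\mu_n$ on $X$. Each point over a singular point of $Y$ is a reduced isolated fixed point for $\mu_q\subset\mu_n$.
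\end{lemma}

\proof
We compute the normalization near each closed point $y\in Y$. In all cases it is generated by homogeneous elements, so $\pi_*(\O_X)$ is graded and $\mu_n$ acts.

Suppose first that $y$ is a smooth point outside $B_Y$. The pullback of $A_j$ to $Y$ has multiplicity $q$, so $\divisor(g)$ is divisible by $n$ near $y$.
Thus $g=\beta f^n$ for a unit $\beta$ and a rational function $f$. Then $\delta(\beta)=\lambda\beta$ is a unit, so $d\beta$ does not vanish at $y$. Hence the equation $w'^n=\beta$ for $w'=w/f$ defines a smooth surface,
which is the normalization.

Suppose next that $y\in B_Y$. Near $y$, the divisor of $g$ is congruent to $B_Y$ or $-NB_Y$ modulo $n$. Since $N$ is prime to $n$, some homogeneous element $w'$ generates the extension and satisfies $w'^n=\beta$,
where $\beta$ is a local equation for $B_Y$. Again this defines a smooth surface.

Finally suppose that $y$ is singular. In the complete local ring, $g$ is the product of a unit, $\xi^{p+1}$ and the $n$-th power of a rational function $f$. The unit has a $(p+1)$-st root, so after rescaling $\xi$ and $\zeta$
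we may assume that it equals one. For $w'=w/f$ the equation becomes $\prod_\kappa(w'^q-\kappa\xi)=0$, where $\kappa$ runs over the $(p+1)$-st roots of unity.
The normalization is generated by $w'$ and $v=\tau/w'$ and $w'^q/\xi$. It is a product of $p+1$ copies of $k[[w',v]]$, with $\xi=\kappa^{-1}w'^q$ and $\zeta=\kappa v^q$. The group scheme $\mu_q$ acts on each copy with weights $(1,-1)$.
\qed

\begin{lemma}
\label{lem:ample}
The dualizing sheaf $\omega_X$ is ample.
\end{lemma}

\proof
Write $\pi^*(B_Y)=nR$. Over the smooth locus of $Y$, the covering is locally given by $w'^n=\beta$, and $\omega_{X/Y}$ is generated by the linear form taking the coefficient of $w'^{n-1}$.
The projection $\pi_*(\O_X)\ra\O_Y$ onto degree zero is $w'^{n-1}$ times this generator. So it is a global section of $\omega_{X/Y}$ with divisor $(n-1)R$, and $K_X=\pi^*(K_Y)+(n-1)R$.
Moreover, $K_Y$ is the pullback of $K_{S/\PP^1}$. Therefore $K_X$ is the pullback, under the finite morphism $X\ra S$, of the $\QQ$-divisor
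$$
D=K_{S/\PP^1}+(1-\tfrac1n)B.
$$
Let $H$ be the pullback of a line, and $B'=B_1+\ldots+B_N$. Up to linear equivalence, we have $F=H-B_0$ and $K_{S/\PP^1}=-H-B_0+\sum A_j$ and $B'=NH-(p+1)\sum A_j$. This gives
$$
D\equiv\Big(p-1+\frac1{p+1}-\frac1n\Big)H+\frac1nF+\Big(1-\frac1n-\frac1{p+1}\Big)B',
$$
with positive coefficients. So $D$ is positive on all curves other than $A_j$ and $B_i$. For these one computes
$$
(D\cdot A_j)=p-\frac1q\quadand(D\cdot B_0)=\frac1n\quadand(D\cdot B_i)=\frac pn\quad(i\geq 1).
$$
As $D$ is numerically effective in the sense of the above formula and positive on every curve, we also get $D^2>0$. By the Nakai Criterion, $D$ is ample.
\qed

\medskip
\emph{Proof of Theorem \ref{thm:multiplicative}.}
Consider the quotient $Y'=X/\mu_q$, whose function field is generated over $k(Y)$ by a $(p+1)$-st root of $g$. The general fiber of $Y'\ra E$ is a tame cyclic covering of the projective line of degree $p+1$,
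totally ramified at $N+1$ points. It is a smooth connected curve with canonical degree $p^3+p^2-2>0$. A rational curve on $X$ lies in a fiber over $E$, and maps onto a rational curve in $Y'$.
So there are only finitely many of them.

By Theorem \ref{thm:abelian} we have $\Aut^0_{X/k}=\mu_{q'}$ for some multiple $q'$ of $q$. This group scheme is commutative, so it stabilizes the fixed scheme of $\mu_q$. By Lemma \ref{lem:covering smooth} it thus has a fixed point on $X$.
The morphism $X\ra E$ has connected fibers, and the components of $R$ are sections, so the direct image of $\O_X$ is $\O_E$. Hence the action of $\mu_{q'}$ descends to $E$. There it is an action by translations with a fixed point, and therefore trivial.
Consequently $\mu_{q'}$ acts on the generic fiber of $Y'\ra E$. This is a smooth curve of genus at least two, so the action on $Y'$ is trivial as well.
Since $\mu_{q'}$ acts faithfully on $k(X)$, its field of invariants has index $q'$. This field contains $k(Y')$, which has index $q$. Thus $q'=q$.
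\qed

\medskip
Combining Theorem \ref{thm:abelian} and Theorem \ref{thm:multiplicative} with Corollary \ref{cor:additive}, applied to an abelian surface, we arrive at:

\begin{corollary}
\label{cor:list}
The restricted Lie algebras $H^0(X,\Theta_{X/k})$ of smooth surfaces of general type are precisely $k^n$ with $n\geq 0$ and $\liegl_1(k)$. In every positive characteristic, each of them
occurs on a surface that is not uniruled.
\end{corollary}

\end{document}
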